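\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[Rigid curves and components rigid in moduli]{Rigid curves and components rigid in moduli of the Hilbert scheme of smooth curves in $\PP^r$ for every $r\ge4$}
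\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathcal{H}_{d,g,r}$ be the Hilbert scheme of smooth curves of degree $d$ and genus $g$ in $\PP^r$, and let $\pi$ be its natural map to $\mathcal{M}_g$. Keem, Kim and Lopez proved that, for $g>0$, no component of $\mathcal{H}_{d,g,3}$ is contracted to a point by $\pi$, and they obtained the same conclusion for $r\ge4$ in a restricted range of $d$ and $g$. We show that $r=3$ is the only case in which no restriction is needed. For every $r\ge4$ there are smooth non-degenerate curves in $\PP^r$, of arbitrarily large genus, all of whose first order deformations are induced by projective transformations. More generally, for every $r\ge4$ and $k\ge0$ we construct, in arbitrarily large genus, generically smooth components of dimension $r^2+2r+k$ with exactly $k$ moduli.
\end{abstract}

\maketitle

\section{Set-up, terminology and preliminary facts}

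For $r\ge3$, we write $\mathcal{H}_{d,g,r}$ for the union of those components of the Hilbert scheme of $\PP^r$ whose general member is a smooth, irreducible, non-degenerate curve of degree $d$ and genus $g$. Forgetting the embedding gives a rational map
\[ \pi:\mathcal{H}_{d,g,r}\dashrightarrow\mathcal{M}_g. \]
As in \cite{KKL}, a component $\mathcal{Z}$ is \textbf{rigid in moduli} if $\pi(\mathcal{Z})$ is a point. A smooth, irreducible, non-degenerate curve is \textbf{rigid} if its orbit under $PGL(r+1)$ is open in the Hilbert scheme. The closure of such an orbit is a component rigid in moduli.

Harris and Morrison \cite[1.47]{HM} conjectured that the rational normal curves are the only rigid curves. A stronger conjecture, recorded in \cite{KKL}, excludes all components rigid in moduli with $g>0$. Keem, Kim and Lopez proved both conjectures for $r=3$ \cite[Corollary 3.6]{KKL}. For $r\ge4$ they proved the second one when $g$ lies below an explicit linear function of $d$ \cite[Theorem 4.1]{KKL}. At the other end of the range, Chen \cite{C} showed that a curve in $\PP^4$ with $g>3d^{3/2}+O(d)$ is not rigid. For components with the expected number of moduli, or with fewer, see \cite{S} and \cite{K}.

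\medskip
We prove that both conjectures fail for every $r\ge4$, so that they hold precisely when $r=3$ (Corollary \ref{cor:main}). In fact, for all $r\ge4$ and $k\ge0$, there are generically smooth components $\mathcal{Z}$ of arbitrarily large genus with $\dim\mathcal{Z}=r^2+2r+k$ and $\dim\pi(\mathcal{Z})=k$ (Theorem \ref{thm:main}).

Our curves are the preimages $C_n$, under the $n$-th power map of the torus $(\CC^*)^r$, of a rational curve chosen in Section 2. They are sent to $\PP^r$ by a dominant rational map $f$ of the torus whose degree does not depend on $n$. In Section 3 we show that, for large $n$, every first order deformation of $f(C_n)$ comes from deforming $f$ and the rational curve. In Section 4 we take for the coordinates of $f$ products of binomials and of their inverses, and we find by a counting argument a choice that embeds $C_n$. The curve $C_n$ meets the base locus of this map in many points. In Section 5 we show that these incidences leave only the asserted deformations.

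Abelian covers have been used to control Hilbert schemes of curves, in different ways, in \cite{FP} and \cite{V}. The modifications of the normal bundle in Lemma \ref{lem:van} adapt a technique of \cite{HH} and \cite{GHS}. The passage from vanishing subsums to cosets in Lemma \ref{lem:anti} is a standard device; cf.\ \cite{L}.

\vskip 4pt
The ground field is $\CC$. Recall that the tangent space of the Hilbert scheme at $C$ is $H^0(C,N_{C/\PP^r})$, and that $\dim PGL(r+1)=r^2+2r$. The group of $n$-th roots of unity is $\mu_n$. A quantity is \emph{bounded} if it has a bound independent of $n$, and the notation $O(\cdot)$ refers to $n\to\infty$. A \emph{grid} of size $n$ in a torus, or in a translate of a subtorus, is an orbit of its group of $n$-torsion points.

\begin{lem}\label{lem:grid}
A subvariety of $(\CC^*)^s$ of pure dimension $j$ and degree $D$ contains at most $Dn^j$ points of a grid of size $n$.
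\end{lem}

\begin{proof}
We may assume that the subvariety is irreducible and that $j>0$. Choose a coordinate that is not constant on it, cut with the $n$ hyperplanes given by the values of this coordinate on the grid, and use induction on $j$.
\end{proof}

In particular, for large $n$, a rational function of bounded degree is zero if it vanishes at all the points of a grid that lie outside some hypersurface of bounded degree. We also need a uniform statement on roots of unity.

\begin{thm}[Evertse \cite{E}]\label{thm:ev}
Let $a_1,\dots,a_s\in\CC^*$. The equation $\sum a_i\zeta_i=1$ has at most $(s+1)^{3(s+1)^2}$ solutions in roots of unity for which no non-empty subsum of the left side vanishes.
\end{thm}

\begin{lem}\label{lem:anti}
Let $\Gamma\subset\CC^*$ be a coset of $\mu_n$, let $h$ be a M\"obius transformation, and let $\tilde h:\Gamma\to\CC$ agree with $h$ at all but at most two points. Let $\lambda\in\CC$.
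\begin{enumerate}
\item[(i)] The equation $\sum_{i=1}^s\tilde h(c_i)=\lambda$ has $O(n^{s/2})$ solutions in $\Gamma^s$.
\item[(ii)] If $\tilde h$ never vanishes and $h$ has a zero or a pole in $\CC^*$, the same holds for $\prod_{i=1}^s\tilde h(c_i)=\lambda$.
\end{enumerate}
The implied constants depend only on $s$.
\end{lem}

\begin{proof}
By induction on $s$, it suffices to count the solutions with $\tilde h(c_i)=h(c_i)$ for all $i$. Clearing denominators gives an equation $\sum_I a_Ic^I=0$, in which the $c^I$ are square-free monomials. For each solution, split this sum into minimal vanishing subsums. By Theorem \ref{thm:ev}, there are boundedly many possibilities for the splitting and for the ratios $c^I/c^J$ within each subsum. Hence the solutions lie in a bounded number of translates $U$ of subtori, on each of which the equation holds identically.

On $U$, each $c_i$ is a constant times a character $\chi_i$. We claim that every non-trivial $\chi_i$ is a rational multiple of some $\chi_j$ with $j\ne i$. If $h$ has a pole at $c_*\in\CC^*$, or a zero there in case (ii), this holds because the singularity along $c_i=c_*$ must be cancelled by another term. Otherwise we are in case (i) with $h(c)=ac^{\pm1}+b$, and the claim follows from the linear independence of characters. Thus $\dim U\le s/2$, and $U$ contains at most $n^{s/2}$ points of $\Gamma^s$.
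\end{proof}

\section{Rational curves in a torus with prescribed incidences}

From now on $r\ge4$ and $k\ge0$ are fixed. Let $T=(\CC^*)^r$, with coordinates $x_1,\dots,x_r$, and let $\eps_1,\dots,\eps_r$ be the standard basis of $\ZZ^r$. A vector $w\in\ZZ^r$ defines a character $x^w$ and a one-parameter subgroup $\lambda_w$. We identify $\nu\in\CC^r$ with the invariant vector field $\partial_\nu=\sum\nu_ax_a\,\partial/\partial x_a$.

Put $q=30!$, and let $\cV$ be the set of primitive vectors in $[1,K]^r\cap\ZZ^r$. For $K$ large we have
\begin{gather}
\#\{v\in\cV:\omega\cdot v\in\ZZ\}\le|\cV|/20\qquad\text{if }\omega\in\QQ^r,\ q\omega\notin\ZZ^r,\label{V1}\\
\sum_{v\in\cV}|u\cdot v|\ge3r(q^r+2r+1)\,|\cV|\max_a|u_a|\qquad\text{for all }u\in\ZZ^r.\label{V2}
\end{gather}
Indeed $|\cV|\ge\frac9{10}K^r$. If all coordinates of $v$ but the $a$-th are fixed and $q\omega_a\notin\ZZ$, then $\omega\cdot v\in\ZZ$ for at most $K/31+1$ values of that coordinate. Likewise $|u\cdot v|<c|u_a|$ for at most $2c+1$ values. By \eqref{V1}, a hyperplane contains at most $|\cV|/20$ elements of $\cV$.

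A basis of $\ZZ^r$ is \emph{adapted} to $v$ if all its members but one are orthogonal to $v$. Take the standard basis together with one basis adapted to each $v\in\cV$, and let $L\ge3$ bound the absolute values of all their entries. Adjoin the vectors $\eps_a\pm L\eps_{a+1}$, with indices modulo $r$. Keep one vector out of each opposite pair, retaining the $\eps_a$, and call the resulting set $\cW_0$.

Put $v_a^\pm=L\eps_a\pm\eps_{a+1}$. Let $X\supset T$ be the smooth toric variety whose maximal cones are the rays through the elements of $\cV$, the cones $\langle\eps_a,v_a^+\rangle$ and $\langle\eps_a,v_a^-\rangle$, and the negatives of all these. Let $D_v$ be the divisor of the ray through $v$. No $w\in\cW_0$ takes both signs on a cone, so each $x^w:X\to\PP^1$ is a morphism. The differentials of these morphisms span every cotangent space of $X$.

\vskip 4pt
We call a two-element subset $e\subset\{0,\dots,r\}$ an \emph{edge}. Let $\mathcal{E}$ be the set of edges, and let $\mathcal{I}$ be the set of pairs $\iota=\{(e,a),(e',b)\}$, where $e,e'$ are disjoint edges and $a\ne b$ lie in $\{1,\dots,r\}$. Put $\ell_0=2|\mathcal{E}|+4|\mathcal{I}|+4$. For $\ell\ge0$, let $v_1,\dots,v_m$ be a list containing each $\pm\eps_a$ exactly $\ell_0$ times, each of $\pm v_a^+$ and $\pm v_a^-$ once, and each $\pm v$ with $v\in\cV$ exactly $\ell$ times. We group the list into pairs of opposite vectors, and we put $M=\ell|\cV|$. Consider the curves
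\[ \gamma(t)=\tau\prod_{j=1}^m\lambda_{v_j}(t-t_j),\qquad\tau\in T, \]
where $\Sigma=\{t_1,\dots,t_m\}$ consists of distinct points of $\CC$. We call $t_j$ a \emph{puncture of direction} $v_j$. We also choose points $\theta_e\in T$ and distinct \emph{marked points} $p_e,p_\iota,p'_\iota\in\CC\setminus\Sigma$, for $e\in\mathcal{E}$ and $\iota=\{(e,a),(e',b)\}\in\mathcal{I}$, subject to
\begin{equation}\label{inc}
\gamma(p_e)=\theta_e,\qquad \gamma_a(p)=\theta_{e,a}\ \text{ and }\ \gamma_b(p)=\theta_{e',b}\quad\text{for }p=p_\iota,\,p'_\iota.
\end{equation}
These are independent affine-linear conditions on the polynomials $P_a=\tau_a\prod_{v_j=\eps_a}(t-t_j)$ of degree $\ell_0$. Using the $P_a$ as coordinates, we see that all these data are parametrized by a smooth irreducible variety $\cP$.

Let $\xi=d\log\gamma=\sum v_j\,dt/(t-t_j)$. If $\gamma$ is an immersion, the sequence
\begin{equation}\label{N}
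0\to T_{\PP^1}(-\Sigma)\xrightarrow{\ \xi\ }\cO_{\PP^1}^{\,r}\to N\to0
\end{equation}
defines a vector bundle $N$, whose fibre at $t_j$ is $\CC^r/\CC v_j$. The sections of $N$ coming from $\CC^r$ are called \emph{constant}. Finally, fix an edge $e_0$ and put
\[ S(e,w)=\{t\in\PP^1:\gamma(t)^w=\theta_e^w\},\qquad S_0=S(e_0,\eps_1). \]

\begin{lem}\label{lem:gen}
A general point of $\cP$ has the following properties, for all $w,w'\in\cW_0$.
\begin{enumerate}
\item[(i)] The map $\gamma$ embeds $\PP^1\setminus\Sigma$ in $T$. If $i\ne j$ and $v_i=\pm v_j$, then $\gamma$ takes different values in $T/\lambda_{v_j}$ at $t_i$ and $t_j$.
\item[(ii)] No $S(e,w)$ contains a puncture. If $e\ne e'$ and $S(e,w)$ meets $S(e',w')$, then $e\cap e'=\emptyset$ and $w,w'$ are distinct standard basis vectors.
\item[(iii)] The form $w\cdot\xi$ vanishes neither at a marked point nor on $S_0$. For $a\ne b$, the ratio $\xi_b/\xi_a$ takes different values at $p_\iota$ and $p'_\iota$.
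\end{enumerate}
\end{lem}

\begin{proof}
Choose all the data other than the $P_a$ generally. By the choice of $\ell_0$, we can prescribe freely the values and first derivatives of the $P_a$ at the marked points and at any two further points, except for the values fixed by \eqref{inc}. At unmarked points of $\PP^1\setminus\Sigma$, each of the excluded behaviours therefore imposes more conditions than the number of points involved. At a marked point the derivative is general, and the only relations $\gamma^w=\theta_e^w$ are those imposed by \eqref{inc}. At the punctures, the values of $\gamma$ in $T/\lambda_{v_j}$ are general and pairwise independent; if $v_j=\pm\eps_a$, one keeps $P_a$ fixed and varies the other polynomials.
\end{proof}

The next lemma is the main reason for the hypothesis $r\ge4$.

\begin{lem}\label{lem:van}
For $\ell$ large, a general point of $\cP$ has the following properties.
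\begin{enumerate}
\item[(i)] $H^0(N(-j))=0$ for $j\ge4M/5$.
\item[(ii)] Let $0\ne u\in\ZZ^r$ and $\nu\in H^0(N)$. Suppose that, for each $v\in\pm\cV$ with $u\cdot v<0$, the section $\nu$ has the same value at all punctures of direction $v$. Then $\nu$ is constant.
\end{enumerate}
\end{lem}

\begin{proof}
These are finitely many open conditions, so we may check them one at a time by degeneration. Let $\bar\xi$ and $\bar N$ belong to a general curve of the family with $\ell=0$. Choose general points $z_{v,i}$, for $v\in\cV$ and $1\le i\le\ell$. Insert punctures of directions $v$ and $-v$ at $z_{v,i}$ and $z_{v,i}+h$, and adjust the $P_a$ holomorphically in $h$ so that \eqref{inc} still holds. Near $z=z_{v,i}$ we have
\[ \xi=\xi'-\frac{h\,v\,dt}{(t-z)(t-z-h)}, \]
where $\xi'$ is holomorphic and equals $\bar\xi$ for $h=0$. Hence $N$ has a local frame consisting of $v/((t-z)(t-z-h))$ and of $r-2$ constant vectors. As $h\to0$, it follows that $N$ specializes to the bundle $N'$ of sections of $\bar N$ having at each $z_{v,i}$ at most a double pole in the direction $v$.

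Any $r-1$ independent elements of $\cV$ frame $\bar N$ over an open set. If the corresponding points $z_{v,i}$ come together at a point $z$ of that set, then $N'$ specializes locally to $\bar N(2z)$. Every subset of $\cV$ splits into such $(r-1)$-tuples and a remainder contained in a hyperplane, hence of size at most $|\cV|/20$. Thus $N'$ specializes to a subsheaf of $\bar N(j)$ with
\[ j\le\frac{2M}{r-1}+\frac{M}{10}\le\frac{23}{30}M. \]
Since $\bar N$ does not depend on $\ell$, this proves (i).

For (ii), let $U=\{v\in\cV:u\cdot v\ne0\}$. In the limit, the unknowns are $\nu\in H^0(N')$ and $\beta_v\in\CC^r/\CC v$ for $v\in U$, and the equations say that $\nu-\beta_v$ vanishes at each $z_{v,i}$ as a section of $N'$. By semicontinuity, it is enough to find positions of the $z_{v,i}$ for which the only solutions are the constant ones.

Let $N''$ be obtained from $\bar N$ by making the above modifications only for $i>2|\cV|$, and then twisting by $-z_{v,i}$ for $v\in U$ and $i>2|\cV|$. In the same specialization, a tuple in $U$ now contributes a twist of degree $3-r\le-(r-1)/3$. These tuples cover at least $9/10$ of $\cV$, and every other vector contributes at most $2$. Each index $i$ thus contributes at most $-|\cV|/10$. For $\ell$ large we can therefore fix the points with $i>2|\cV|$ so that $H^0(N''(4|\cV|^2))=0$.

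Suppose that there is a non-constant solution for every position of the remaining $2|\cV|^2$ points. Move these points so that, for each pair $v\ne v'$ in $U$, a point of type $v$ collides with one of type $v'$ at each of two general points $z,z'$. After normalizing modulo constants we obtain a non-constant limit $(\nu,(\beta_v))$. Near $z$ the images of the sections in $\bar N/\langle v,v'\rangle$ are holomorphic and converge uniformly. Hence $\beta_v-\beta_{v'}\in\langle v,v',\bar\xi(z)\rangle$. The same holds at $z'$, so $\beta_v-\beta_{v'}\in\langle v,v'\rangle$.

The affine lines $\beta_v+\CC v$ therefore meet in pairs. They are not coplanar, so they have a common point. Subtracting it, we may assume that all $\beta_v$ vanish. Then $\nu$ is a section of $N''(4|\cV|^2)$, so $\nu=0$. This is a contradiction.
\end{proof}

We now linearize \eqref{inc}. Let $\cT\subset H^0(N)$ consist of the sections $\nu$ for which there are vectors $\delta_e\in\CC^r$ with two properties: $\delta_e$ represents $\nu(p_e)$, and, for each $\iota=\{(e,a),(e',b)\}$, both $\nu(p_\iota)$ and $\nu(p'_\iota)$ have representatives with $a$-th coordinate $\delta_{e,a}$ and $b$-th coordinate $\delta_{e',b}$. By Lemma \ref{lem:gen}(iii), $\nu$ determines the $\delta_e$. For $p\in S_0$, let $\nu_p\in\CC^r$ be the representative of $\nu(p)$ whose first coordinate is $\delta_{e_0,1}$.

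\begin{prop}\label{prop:pin}
There are an $\ell$ with $m\le3M$, a point of $\cP$ satisfying Lemmas \ref{lem:gen} and \ref{lem:van}, and a finite set $\cW\supset\cW_0$ of pairwise non-proportional primitive vectors, such that the following hold for all $w,w'\in\cW$.
\begin{enumerate}
\item[(i)] The map $x^w:X\to\PP^1$ is a morphism, no $S(e,w)$ contains a puncture, and $w\cdot\xi$ vanishes neither at a marked point nor on $S_0$.
\item[(ii)] If $e\ne e'$ and $S(e,w)$ meets $S(e',w')$, then $e\cap e'=\emptyset$ and at least one of $w,w'$ is a standard basis vector.
\item[(iii)] Let $\cT_0\subset\cT$ be defined by the equations $w\cdot(\nu_p-\delta_{e_0})=0$, for $w\in\cW\setminus\cW_0$ and $p\in S_0\cap S(e_0,w)$. Then $\dim\cT_0\le r+k$.
\item[(iv)] The point lies on a smooth germ $\cP_0\subset\cP$ along which $(\PP^1,\Sigma)$ has $k$ moduli and the set $\Sigma\cup\bigcup_{e,w}S(e,w)$ has constant cardinality.
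\end{enumerate}
\end{prop}

\begin{proof}
Pass to an irreducible \'etale cover, ordering $S_0$, of the open set given by the two lemmas. By \eqref{N}, the quotient $H^0(N)/\CC^r=H^1(T_{\PP^1}(-\Sigma))$ is the space of first order deformations of $(\PP^1,\Sigma)$. Thus every section of $N$ is a variation $\dot\gamma/\gamma$, and choosing a representative of its value at a point amounts to choosing a motion of that point. Hence the tangent space of $\cP$ maps onto $\cT$, with $\delta_e=\dot\theta_e/\theta_e$. The codimension of $\cT$ in $H^0(N)$ has a bound independent of $\ell$, so $\dim\cT\ge r+k$ for $\ell$ large.

Put $u_i=\eps_i+\sum_a\eps_a$ for $2\le i\le r$. Together with $\eps_1$, these vectors form a basis of $\QQ^r$. The function
\[ \varphi_{p,i}=(\gamma(p)/\theta_{e_0})^{u_i},\qquad p\in S_0, \]
has logarithmic differential $u_i\cdot(\nu_p-\delta_{e_0})$. If all these differentials vanish, then $\nu-\delta_{e_0}$ vanishes on $S_0$. Since $|S_0|\ge M$, Lemma \ref{lem:van}(i) shows that $\nu$ is constant.

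We can therefore select $\dim\cT-r-k$ of the functions $\varphi_{p,i}$ that define a submersion from a dense open set to a torus. Its image contains a torsion point. Choose a very general point on a component of the fibre over that torsion point, and let $\cP_0$ be the germ of the fibre. Then (iv) holds for every finite set $\cW$.

We adjoin to $\cW_0$, one after the other, the primitive vectors
\[ w^{(i)}=\eps_1+Q_iu_i,\qquad 2\le i\le r, \]
where the $Q_i$ are large factorials. The entries of $w^{(i)}$ lie between $Q_i$ and $2Q_i$. As $L\ge3$, the vector $w^{(i)}$ is strictly positive or strictly negative on each cone of $X$, and (i) holds for large $Q_i$. Let $p$ range over the finitely many points of the sets $S(e',w')$ already present. For $Q_i$ large,
\begin{equation}\label{pin}
p\in S(e,w^{(i)})\iff p\in S(e,\eps_1)\ \text{ and }\ (\gamma(p)/\theta_e)^{u_i}\text{ is a root of unity}.
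\end{equation}
In particular the equations of $\cT_0$ include the vanishing of the differentials of the selected functions, which gives (iii).

The sets $S(e,\eps_1)$ are pairwise disjoint. Taking $p=p_{e'}$ in \eqref{pin}, we see that the sets $S(e,w^{(i)})$ are also pairwise disjoint. For $w\ne w'$, by \eqref{pin}, a point of $S(e,w)\cap S(e',w')$ remains in this intersection when the new vectors among $w,w'$ are replaced by $\eps_1$. So (ii) follows from Lemma \ref{lem:gen}(ii).
\end{proof}

These data remain fixed for the rest of the paper.

\section{Normal fields along Kummer covers of large degree}

Let $C_n$ be the smooth projective curve defined by $x_a^n=\gamma_a(t)$ for $1\le a\le r$. It is a connected Galois cover of $\PP^1$ with group $\mu_n^r$. The part $C_n^\circ$ over $\PP^1\setminus\Sigma$ is \'etale over it and embeds in $T$. We call the other points \emph{boundary points}.

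Using a basis adapted to $v_j$, choose characters $y_0$ and $y=(y_1,\dots,y_{r-1})$ such that $y_0$ is an equation of $D_{v_j}$ and $y$ gives coordinates on $T/\lambda_{v_j}$. The $n^{r-1}$ points over $t_j$ form a grid in $T/\lambda_{v_j}$. At each of them $y_0$ is a local parameter, while $t$ and $y$ are holomorphic functions of $y_0^n$. Thus $C_n$ embeds in $X$, transversally to the boundary, and its normal bundle is the pull-back of $N$. Its genus satisfies
\begin{equation}\label{genus}
2g-2=n^{r-1}\big((m-2)n-m\big).
\end{equation}
For large $n$, no non-zero Laurent polynomial of bounded degree vanishes on $C_n$, because its monomials belong to distinct characters of $\mu_n^r$.

\begin{lem}\label{lem:div}
Let $\Delta\in\CC[x]$ be irreducible and not a monomial, and let $\sigma\in H^0(\cO_{\PP^1}(c))\otimes\CC[x]$ with $c\le q^rm$. Suppose that both have bounded degree and that $n$ is large. If $\sigma/\Delta$ is regular on $C_n^\circ$, then $\Delta$ divides $\sigma$.
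\end{lem}

\begin{proof}
Suppose not, and let $D=\deg\Delta$. We estimate in two ways the number $z$ of zeros of $\Delta$ on $C_n^\circ$, counted with multiplicity.

By hypothesis, $z$ is the length of the intersection of $C_n^\circ$ with the complete intersection $\{\Delta=\sigma=0\}\subset\PP^1\times\PP^r$. Replace the $r$ equations of $C_n^\circ$ by $r-1$ general linear combinations of them. These have degree $n$ in $x$ and bounded degree in $t$, and the intersection points remain isolated. B\'ezout's inequality gives
\begin{equation}\label{upper}
z\le q^rmD\,n^{r-1}+O(n^{r-2}).
\end{equation}

On the other hand $z=-\sum\ord_P\Delta$, where $P$ runs over the boundary points. Let $o_j$ be the minimum of $u\cdot v_j$ over the exponents $u$ of $\Delta$. Two of these exponents differ by at least $D/r$ in some coordinate. Grouping opposite directions and using \eqref{V2} and $m\le3M$, we get
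\begin{equation}\label{width}
-\sum_jo_j\ge(q^r+2r+1)mD.
\end{equation}
Over $t_j$, write $\Delta=y_0^{o_j}(\Delta_0(y)+y_0\Delta_1(y)+\cdots)$. At a boundary point $P$ the terms have distinct orders modulo $n$. Therefore
\[ \ord_P\Delta\le o_j+n\ord_{t=t_j}\Delta_0\big(y(P)\exp(\eta(t)/n)\big), \]
where $\eta$ is the primitive of $\xi$ modulo $v_j$ that vanishes at $t_j$. The last order is finite. It is also bounded, since the conditions that it exceed $1,2,\dots$ define a descending chain of closed subsets in the space of triples $(\Delta_0,y(P),1/n)$.

Let $\kappa_j$ be the largest order of vanishing at $t_j$ in the linear series
\[ \{w\cdot\xi:w\in\CC^r\}\subset H^0(\Omega_{\PP^1}(\Sigma)). \]
By Pl\"ucker's formula this series has total ramification at most $rm$, so $\sum\kappa_j\le2rm$. Let $\Delta'$ be an irreducible factor of $\Delta_0$, and let $\mathfrak{h}$ be the Lie algebra of the stabilizer of $\{\Delta'=0\}$ in $T/\lambda_{v_j}$. Modulo $\mathfrak{h}$, the function $\eta$ has order at most $\kappa_j$, and its leading coefficient is not everywhere tangent to $\{\Delta'=0\}$. So $\Delta'(y\exp(\eta/n))$ has order at most $\kappa_j$, unless $y$ lies in a set of codimension two and bounded degree.

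Apply Lemma \ref{lem:grid} in $T$ to the factors of the initial form of $\Delta$, whose degrees add up to at most $D$. Since a grid in $T$ maps $n$-to-one onto a grid in $T/\lambda_{v_j}$, we obtain
\[ \sum_{P\text{ over }t_j}\ord_P\Delta\le(o_j+\kappa_jD)\,n^{r-1}+O(n^{r-2}). \]
With \eqref{width} this gives $z\ge(q^r+1)mD\,n^{r-1}-O(n^{r-2})$, contradicting \eqref{upper}.
\end{proof}

We call a rational map $f:X\dashrightarrow\PP^r$ \emph{admissible} if it satisfies the following conditions.
\begin{enumerate}
\item[(A1)] It is defined and \'etale at a general point of each $T$-orbit of $X$.
\item[(A2)] At a general point of any prime divisor of $T$, we have $df(\xi(t))\ne0$ for all $t\in\PP^1$.
\item[(A3)] On the open orbit of $D_{\pm\eps_a}$, outside a subset of codimension two in that orbit, $f$ is defined and $\partial f/\partial(x_a^{\pm1})\ne0$.
\end{enumerate}
If $f$ is given by a vector $F$ of rational functions, then a rational section of $f^*T_{\PP^r}$ is a vector $\dot F$ of rational functions modulo multiples of $F$. It is regular along a prime divisor exactly when it has a representative with $\ord\dot F\ge\ord F$, the order of a vector being the least order of its entries.

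\begin{prop}\label{prop:ext}
Let $n$ be a large prime, and let $f$ be an admissible map of bounded degree that embeds $C_n$ in $\PP^r$. Then every section of $N_{C_n/\PP^r}$ is the class of
\[ df(\nu)+V, \]
where $\nu\in H^0(\PP^1,N)$, and $V$ is a rational section of $f^*T_{\PP^r}$ of bounded degree that is regular along every prime divisor of $(\PP^1)^r$.
\end{prop}

\begin{proof}
The section is $df(\eta)$ for a rational section $\eta$ of $N$ on $C_n$. We pull everything back to $C_{qn}$, whose coordinates we call $z$, by putting $x=z^q$. Let $B=C_q$. The map $z\mapsto z^n$ is a cover $C_{qn}\to B$ with ramification index $n$ at the boundary. Let $F(z)$ be a vector of polynomials without common factor representing $f(z^q)$.

\smallskip
\noindent STEP 1: \emph{We have $\eta=\eta_0(z)+\sum h_i(z)\nu_i$, where $\eta_0\in\CC(z)^r$ and $h_i\in\CC(z)$ have bounded degree, and the $\nu_i$ form a basis of a complement to the constants in $H^0(B,N)$.}

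Let $\Delta=\det(F,\partial_{\eps_1}F,\dots,\partial_{\eps_r}F)$. By Cramer's rule, $\Delta\eta$ is regular on $C_{qn}^\circ$ and has poles of bounded order at the boundary. The same holds for each of its eigencomponents under $\mu_{qn}^r$. A non-zero eigencomponent has the form $z^u\nu'$, with $\nu'$ a rational section of $N$ that is regular outside $\Sigma$. Put
\[ o_j=\ord_{t_j}\nu'+\frac{u\cdot v_j}{qn}. \]
Then $o_j\ge-O(1/n)$, and $\sum o_j<4M/5$ by Lemma \ref{lem:van}(i). For each opposite pair, $o_j+o_{j'}$ is an integer, hence non-negative. It therefore vanishes for more than $M/5$ of the $M$ pairs coming from $\cV$.

It follows that $u\cdot v/qn$ is within $O(1/n)$ of an integer for more than $|\cV|/5$ elements $v\in\cV$. These elements span $\QQ^r$. Hence $u/qn=\omega+O(1/n)$, where $\omega$ has bounded denominator, and for large $n$ we have $\omega\cdot v\in\ZZ$ for all these $v$. By \eqref{V1}, $q\omega\in\ZZ^r$. Thus
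\[ z^u\nu'=z^{u'}\cdot(z^n)^{q\omega}\nu' \]
with $u'$ bounded. The section $(z^n)^{q\omega}\nu'$ comes from $B$. Its poles on $C_{qn}$ have orders that are bounded and divisible by $n$, so it is regular. This proves Step 1.

\smallskip
\noindent STEP 2: \emph{The $h_i$ are Laurent polynomials, and $df(\eta_0)$ is regular along every prime divisor of $T$.}

Step 1 extends $\eta$ to $B\times T$. The coordinates of
\[ \Theta=F\wedge\partial_\xi F\wedge\partial_\eta F \]
lie in $H^0(B,\cO_{\PP^1}(m-2))\otimes\CC(z)$. They are regular on $C_{qn}^\circ$, because $df(\eta)$ is a regular normal field. Suppose that one of them has a pole along a prime divisor $\{\Delta'=0\}$ of $T$. Multiplying it by a polynomial, we get a quotient $\sigma/\Delta'$, regular on $C_{qn}^\circ$, with $\Delta'\nmid\sigma$. Both properties persist when $\sigma$ is replaced by its norm from $B$ to $\PP^1$. This contradicts Lemma \ref{lem:div}, so $\Theta$ has no poles on $B\times T$.

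Let $R$ be the local ring of a prime divisor of $T$, and let $\mathcal{L}$ be the pull-back of $T_{\PP^1}(-\Sigma)$ to $B$. By (A2), $df(\xi)$ makes $\mathcal{L}$ a subbundle of $f^*T_{\PP^r}$ on $B\times\operatorname{Spec}R$. The regularity of $\Theta$ says that $df(\eta)$ is a regular section of the quotient. Its coboundary in $H^1(B,\mathcal{L})\otimes R$ is $\sum h_i\,\partial\nu_i$, where $\partial$ is the coboundary of \eqref{N} on $B$. The $\partial\nu_i$ are independent, so $h_i\in R$. Then $df(\eta_0)$ gives a regular section of the quotient with zero coboundary. Since $H^0(B,\mathcal{L})=0$, it is itself regular.

\smallskip
\noindent STEP 3: \emph{The $h_i$ are constant, and $w\cdot\eta_0$ is regular along $D_v$ whenever $w\cdot v=0$.}

Write $\sum h_i\nu_i=\sum_uz^u\nu^{(u)}$. Let $b\in B$ lie over a puncture of direction $v$, and use coordinates $(y_0,y)$ as above, now formed from $z$. The points $P\in C_{qn}$ over $b$ form a grid of size $n$. By (A1), $\eta$ is regular at $P$ as long as $y(P)$ avoids a hypersurface of bounded degree. Near $P$, both $y$ and the point of $B$ are constant to order $n$ in $y_0$, while all the poles in question have bounded order. Hence, for $w\cdot v=0$, the function
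\[ w\cdot\eta_0(z)+\sum_uz^u\;w\cdot\nu^{(u)}(b) \]
has no polar part in $y_0$ at $y=y(P)$. By Lemma \ref{lem:grid}, it has no polar part for general $y$. Comparing two choices of $b$, we find that $\nu^{(u)}(b)\in\CC^r/\CC v$ depends only on $v$ when $u\cdot v<0$.

Let $u\ne0$, and decompose $\nu^{(u)}$ under $\mu_q^r$. A non-invariant component vanishes at all boundary points of direction $v$ with $u\cdot v<0$. If it were non-zero, its numbers $o_j$, defined as in Step 1, would be non-negative, with $o_j+o_{j'}\ge1$ for at least $19M/20$ pairs. This is excluded by Lemma \ref{lem:van}(i). The invariant component is constant by Lemma \ref{lem:van}(ii). Thus $\nu^{(u)}=0$, and Step 3 follows.

\smallskip
Now average over the Galois group of $C_{qn}\to C_n$, which maps onto that of $B\to\PP^1$ because $n$ is prime to $q$. We obtain $\eta=\eta_0(x)+\nu$ with $\nu\in H^0(\PP^1,N)$, and $\eta_0$ keeps the properties of Steps 2 and 3. Put $V=df(\eta_0)$.

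\smallskip
\noindent STEP 4: \emph{The section $V$ is regular along $x_a=0$ and $x_a=\infty$.}

The two cases are alike, so consider $x_a=0$. By Step 3, only the coordinate $\eta_{0,a}$ can have a pole there. If this pole is at most simple, then $\eta_0$ is a regular vector field along $x_a=0$ and we are done. Suppose that it has order $\kappa\ge2$, and let $h\ne0$ be the restriction of $x_a^\kappa\eta_{0,a}$ to $x_a=0$. The restriction of $x_a^{\kappa-1}V$ is $h\,\partial f/\partial x_a$. By Step 2 and (A3), $h$ is a Laurent polynomial.

Near a general point of $D_{\eps_a}\cap D_{v_a^\pm}$, the two divisors have equations $x_ax_{a+1}^{\mp L}$ and $x_{a+1}^{\pm1}$. By (A1) and Step 2, $\eta_0$ has no other polar divisor there. By Step 3, $\eta_{0,a}\mp L\eta_{0,a+1}$ is regular along $D_{v_a^\pm}$, and it has the same leading term as $\eta_{0,a}$ along $D_{\eps_a}$. Hence $x_{a+1}^{\mp\kappa L}h$ is regular at $x_{a+1}^{\pm1}=0$. Every exponent of $x_{a+1}$ in $h$ is then both at least $\kappa L$ and at most $-\kappa L$, which is absurd.
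\end{proof}

\section{Embeddings of the Kummer covers in $\PP^r$}

Put $s_0=4r+2$, and let $s\ge s_0$ be an integer to be specified shortly. We use indices $\alpha=(e,w,i)$ with $e\in\mathcal{E}$ and $w\in\cW$. If $w$ is a standard basis vector $\eps_a$, we let $1\le i\le s$ and call $\alpha$ a \emph{pole of type} $(e,a)$. Otherwise we let $1\le i\le s_0$ and call $\alpha$ a \emph{zero}. We write $e_\alpha=e$ and $w_\alpha=w$. For each $\alpha$ choose $c_\alpha$ with $c_\alpha^n=\theta_e^w$, and put
\[ h_\alpha=x^w-c_\alpha,\qquad H_\alpha=\{h_\alpha=0\}. \]
Define $f$ by the vector $F=(f_0,\dots,f_r)$, where
\begin{equation}\label{f}
f_i=\prod_{e\ni i}\phi_e,\qquad
\phi_e=\prod_{\substack{\alpha\text{ a zero}\\ e_\alpha=e}}h_\alpha\Big/\prod_{\substack{\alpha\text{ a pole}\\ e_\alpha=e}}h_\alpha .
\end{equation}
Let $Y\subset(\PP^1)^r$ be the closure of the union of the $H_\alpha$ over all zeros. Its multidegree $(d_1,\dots,d_r)$ depends only on $r$ and $\cW$. We take $s$ larger than every $d_a$, and larger than one further constant, depending only on $r$ and $\cW$, that occurs in Step 4 of Proposition \ref{prop:h0}. The map $f$ then has bounded degree.

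\begin{prop}\label{prop:emb}
For every large prime $n$, the $c_\alpha$ can be chosen so that
\begin{enumerate}
\item[(i)] hypersurfaces $H_\alpha$ whose vectors $w_\alpha$ are linearly dependent have no common point in $T$;
\item[(ii)] $f$ is admissible;
\item[(iii)] $f$ embeds $C_n$ in $\PP^r$ as a non-degenerate curve.
\end{enumerate}
\end{prop}

\begin{proof}
Choose the $c_\alpha$ independently and uniformly at random among the allowed values. We show that each property fails with probability $O(1/n)$. For (i) and (ii) it suffices, by Lemma \ref{lem:grid}, to treat a general point $c=(c_\alpha)$ of the whole torus. Then (i) is clear.

Let $z\in X$ lie on no $H_\alpha$. When $x^{w_\alpha}(z)=\infty$, replace $h_\alpha$ by $h_\alpha/x^{w_\alpha}$; this does not change $f$. The derivative of $d\log h_\alpha$ with respect to $c_\alpha$ is a non-zero multiple of the differential of $x^{w_\alpha}:X\to\PP^1$. Hence the covectors $d\log\phi_e$ at $z$ depend submersively on $c$. The incidence matrix of the complete graph has rank $r+1$, so the same holds for $(d\log(f_i/f_0))_{1\le i\le r}$. This proves (A1). It also shows that $df_z(\zeta)=0$ imposes $r$ conditions on $c$, for every tangent vector $\zeta\ne0$.

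Let $z$ lie on exactly one $H_\alpha$. Then $f$ is defined at $z$, and some affine coordinate of $\PP^r$ pulls back to a local equation of $H_\alpha$. Another pulls back to the unit $f_i/f_j$, where we take $i,j\in e_\alpha$ for a pole and $i,j\notin e_\alpha$ for a zero. Thus $df_z(\zeta)=0$ forces $\zeta$ to be tangent to $H_\alpha$, and it imposes at least one condition on the other constants. Only finitely many $\xi(t)$ are tangent to $H_\alpha$. The points on two hypersurfaces have codimension two, both in $T$ and in the open orbit of $D_{\pm\eps_a}$. A count of dimensions now gives (A2) and (A3).

We turn to (iii). For $P\in C_n$ fix a local parameter $z$, and expand a non-zero rational function as
\[ h=\lc_P(h)\,z^j\,\big(1+\ld_P(h)\,z+\cdots\big). \]
Then $\lc_P$ is multiplicative, and $\ld_P$ takes products to sums. We claim that, uniformly in $P\ne P'$, $e$ and $\lambda$, each of the events
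\begin{equation}\label{events}
\lc_P(\phi_e)/\lc_{P'}(\phi_e)=\lambda,\qquad \ld_P(\phi_e)=\lambda
\end{equation}
has probability $O(n^{-2r-1})$.

There is a $w\in\cW_0$ such that $x^w(P)$ and $x^w(P')$ are distinct and one of them lies in $\CC^*$. If one of the points lies in $T$, a coordinate will do. Otherwise use the basis adapted to the direction of $P$, together with Lemma \ref{lem:gen}(i). For all but two values of $c$, the ratio $\lc_P(x^w-c)/\lc_{P'}(x^w-c)$ is a M\"obius function of $c$, with zero $x^w(P)$ and pole $x^w(P')$. Similarly, some $x^w$ is unramified at $P$, and then $\ld_P(x^w-c)$ is a M\"obius function of $c$ away from at most one value. The claim follows from Lemma \ref{lem:anti}, applied to $s_0$ of the constants belonging to $(e,w)$ while the others are held fixed.

Let $S\subset C_n$ be the preimage of $\Sigma\cup\bigcup S(e,w)$. It has $O(n^r)$ points, does not depend on $c$, and contains all zeros and poles of the $\phi_e$. Every ratio $f_i/f_j$ with $i\ne j$ is some $\phi_e$ times a factor independent of it. By \eqref{events}, with probability $1-O(1/n)$ we have
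\begin{equation}\label{sep}
\lc_P(f_i/f_j)\ne\lc_{P'}(f_i/f_j),\qquad\ld_P(f_i/f_j)\ne0
\end{equation}
for all $i\ne j$ and all $P\ne P'$ in $S$.

At every $P\in C_n$, at least two coordinates of $f(P)$ are non-zero. Indeed, at a boundary point all $\phi_e$ have the same order, by Proposition \ref{prop:pin}(i). At any other point, Proposition \ref{prop:pin}(ii) shows that the edges with $\ord_P\phi_e\ne0$ are pairwise disjoint, and that at most one of these orders is positive. So the minimum of $\ord_Pf_i$ is attained at least twice. Consequently \eqref{sep} implies that $f$ is injective on $S$ and is an immersion at the points of $S$.

Next consider $\psi=(f_2:f_3:f_4):C_n\to\PP^2$, which does not involve $\phi_{\{0,1\}}$. Assume (i) and \eqref{sep}. By Lemma \ref{lem:grid}, some point $P$ over $p_{\{2,3\}}$ lies on exactly one $H_\alpha$, with $\alpha$ a pole of edge $\{2,3\}$. The first two coordinates of $\psi(P)$ are non-zero and the third vanishes. Hence the fibre of $\psi$ through $P$ lies in $S$, and by \eqref{sep} it is a single reduced point. Thus $\psi$ is birational onto its image.

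Whenever $\psi$ is birational, its image has degree $O(n^{r-1})$. It then identifies $O(n^{2r-2})$ pairs of points and has $O(n^{2r-2})$ ramification points. These do not depend on $\phi_{\{0,1\}}$. By \eqref{events}, with probability $1-O(1/n)$ the ratio $f_0/f_2$ satisfies \eqref{sep} at all these pairs and points as well. Since $f$ sends $C_n\setminus S$ to points with no vanishing coordinate, $f$ is then an embedding. Finally, the $f_i$ are linearly independent and have bounded degree, so the image is non-degenerate.
\end{proof}

\section{Existence of components of $\mathcal{H}_{d,g,r}$ rigid in moduli for $r\ge4$}

Let $n$ be a large prime and let $f$ be as in Proposition \ref{prop:emb}. In this section we compute $h^0(N_{C_n/\PP^r})$. We begin by showing that the denominators in \eqref{f} define a linear system that is determined by its base locus, even after a small twist. Let $\Pi_e$ be the denominator of $\phi_e$, and put
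\[ \hat f_i=\prod_{e\ni i}\Pi_e^{-1}. \]
The degree of a rational function in one variable is the degree of its numerator minus that of its denominator. Thus $\hat f_i$ has degree $-rs$ in each variable.

\begin{lem}\label{lem:res}
Let $G=G_0/\prod_e\Pi_e$, where $G_0$ is a polynomial that vanishes on $H_\alpha\cap H_\beta$ whenever $\alpha,\beta$ are poles with disjoint edges. If $G$ has degree at most $d_a-rs$ in each $x_a$, then $G=\sum R_i\hat f_i$, with polynomials $R_i$ of degree at most $d_a$ in $x_a$.
\end{lem}

\begin{proof}
Choose for each $a$ a pole of some type $(e_a,a)$. These $r$ hypersurfaces meet in a point $z$, and we call $e_1,\dots,e_r$ the edges of $z$. By partial fractions, $G$ is determined by its $r$-fold residues $\res_zG$. Such a residue vanishes unless the edges of $z$ meet pairwise.

Fix all coordinates of $z$ but the $a$-th. The residue of $G$ in these $r-1$ variables is a function of $x_a$ with simple poles, of degree at most $d_a-rs<-(r-1)s$. Hence:
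\begin{equation}\label{line}
\text{if this function is non-zero, its poles involve at least $r$ edges.}
\end{equation}

For each vertex $i$, order the $r$ edges through $i$. Let $\Omega_i$ be the set of the $s^r$ points having these edges in this order. An edge that meets three distinct edges through $i$ contains $i$, and $r-1\ge3$. So, on a coordinate line through a point of $\Omega_i$, the above function has poles only for edges through $i$. Therefore $\res_zG/\res_z\hat f_i$ is, on $\Omega_i$, a polynomial of degree at most $d_a$ in each $x_a$ separately. It is then the restriction of one polynomial $R_i$ with these degrees. After subtracting $\sum R_i\hat f_i$, we may assume that all residues on the sets $\Omega_i$ vanish.

Suppose that $\res_zG\ne0$ for some $z$. By \eqref{line}, we can change the coordinates of $z$ one at a time, keeping the residue non-zero, until its edges are distinct. As $r\ge4$, they are then the edges through some vertex $i$. Whenever $r-1$ of the edges are distinct edges through $i$, \eqref{line} lets us replace the remaining one by any edge through $i$. Two such moves interchange two edges. We can thus reach a point of $\Omega_i$, which is a contradiction.
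\end{proof}

\begin{prop}\label{prop:h0}
We have $h^0(N_{C_n/\PP^r})\le r^2+2r+k$.
\end{prop}

\begin{proof}
Write a section as $df(\nu)+V$, by Proposition \ref{prop:ext}. We will prove that $\nu\in\cT_0$, and that the section comes from $H^0(T_{\PP^r})$ if $\nu$ is constant. By Proposition \ref{prop:pin}(iii), any $k+1$ sections are then dependent modulo $H^0(T_{\PP^r})$, as required.

Let $J_e$ be the diagonal matrix with entries $1$ in the two places of $e$ and $0$ elsewhere. Put
\[ V_\alpha=\pm\frac{x^{w_\alpha}}{h_\alpha}\,J_{e_\alpha}F, \]
with the sign $+$ for zeros and $-$ for poles. Modulo $F$, each $V_\alpha$ is regular along every prime divisor of $(\PP^1)^r$, and $df(\zeta)=\sum(w_\alpha\cdot\zeta)V_\alpha$ for $\zeta\in\CC^r$.

We first record the condition imposed by a base point. Let $w_\alpha,w_\beta$ be independent, and let $p\in S(e_\alpha,w_\alpha)\cap S(e_\beta,w_\beta)$ be a point where neither $w_\alpha\cdot\xi$ nor $w_\beta\cdot\xi$ vanishes. As $n$ is a large prime, the fibre of $C_n$ over $p$ meets $H_\alpha\cap H_\beta$. It therefore contains a grid in some component $Z$ of this intersection. For $z\in Z$, let $C_z$ be the germ
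\[ t\mapsto z\cdot(\gamma(t)/\gamma(p))^{1/n}. \]
It is transverse to $H_\alpha$ and $H_\beta$, and it is a branch of $C_n$ when $z$ lies in the grid. If moreover $z$ lies on no third hypersurface, then for every representative $\tilde\nu$ of $\nu(p)$,
\begin{equation}\label{base}
W=V+(w_\alpha\cdot\tilde\nu)V_\alpha+(w_\beta\cdot\tilde\nu)V_\beta\quad\text{is a regular normal field along }f(C_z).
\end{equation}
In particular, if $W$ has a pole along $C_z$, its leading coefficient is tangent to $f(C_z)$. In the two cases below this is a condition of bounded degree on $z$. By Lemma \ref{lem:grid}, it holds for general $z\in Z$.

\smallskip
\noindent STEP 1: \emph{Two poles with disjoint edges.}

Let $\alpha,\beta$ be poles of types $(e,a)$ and $(e',b)$, where $\iota=\{(e,a),(e',b)\}\in\mathcal{I}$. By Lemma \ref{lem:gen}(iii), there are unique representatives of $\nu(p_\iota)$ and $\nu(p'_\iota)$ with the same $a$-th coordinate $\delta$ and the same $b$-th coordinate $\delta'$. The intersection $Z=H_\alpha\cap H_\beta$ is irreducible. So \eqref{base} applies to $W=V+\delta V_\alpha+\delta'V_\beta$ for two families of germs $C_z$ and $C'_z$. We claim that $W$ is regular along the exceptional divisor $E$ of the blow-up of $Z$.

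Near a general $z\in Z$, write
\[ F=U/h_\alpha+U'/h_\beta+U'', \]
where $U,U',U''$ are supported on $e$, on $e'$, and on the remaining $r-3$ places, with unit entries there. The fibre of $E$ over $z$ maps isomorphically onto the line $\Lambda$ joining $U(z)$ and $U'(z)$. The germs $f(C_z)$ and $f(C'_z)$ meet $\Lambda$ at distinct points. Modulo $U(z)$ and $U'(z)$, the tangent direction of $f(C_z)$ is
\begin{equation}\label{tang}
\dot U/\dot h_\alpha+\dot U'/\dot h_\beta+U'',
\end{equation}
where dots denote derivatives along the germ. This vector is non-zero.

The vectors \eqref{tang} of the two germs are not proportional. Otherwise they would be equal, since they share the term $U''$. Writing $e=\{i,j\}$, the function $\xi_a^{-1}\partial_\xi\log(f_i/f_j)$ on $Z$ would then be the same for $p_\iota$ and $p'_\iota$. But, for $b'\ne a,b$, its polar part along a pole of type $(\{i,l\},b')$ with $l\notin e$ determines $\xi_{b'}/\xi_a$. This contradicts Lemma \ref{lem:gen}(iii).

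Suppose that $W$ has a pole of order $\kappa\ge1$ along $E$. Its leading coefficient gives a non-zero section of $T_{\PP^r}|_\Lambda(-\kappa)$. The image of this section in
\[ N_{\Lambda/\PP^r}(-\kappa)=\cO_\Lambda(1-\kappa)^{r-1} \]
is zero, being a constant vector proportional to both vectors \eqref{tang} when $\kappa=1$. The section thus lies in $T_\Lambda(-\kappa)=\cO_\Lambda(2-\kappa)$. It vanishes at two points, because the germs are not tangent to $\Lambda$. Hence it is zero, and the claim follows.

\smallskip
\noindent STEP 2: \emph{The number $\delta$ of Step 1 depends only on $(e,a)$.}

Let $i\in e$ and $j\in e'$, and let $\chi$ be the restriction to $H_\alpha$ of
\[ \frac{h_\alpha}{x_a}\,V\big(\log(f_j/f_i)\big). \]
It is regular outside the other hypersurfaces. By Step 1, $W(\log(f_j/f_i))$ is regular along $E$, and it has at most simple poles along $H_\alpha$ and $H_\beta$. So it lies in $(h_\alpha h_\beta)^{-1}(h_\alpha,h_\beta)^2$ near a general point of $Z$. Hence $\chi$ is regular along $Z$, with constant value $-\delta$.

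Let $\beta'$ be a pole of type $(e'',b')$, where $j\in e''$, $e''\cap e=\emptyset$ and $b'\ne a,b$. Then $\chi$ is also regular and constant along $H_\alpha\cap H_{\beta'}$. By Proposition \ref{prop:emb}(i), it is regular at a general point of $H_\alpha\cap H_\beta\cap H_{\beta'}$, so the two constants agree. Since $r-1\ge3$, such steps connect all the possible types $(e',b)$.

We write $\delta_{e,a}$ for this number, and $\delta_\alpha=\delta_{e,a}$ for a pole $\alpha$ of type $(e,a)$. The section
\[ V'=V+\sum_{\alpha\text{ a pole}}\delta_\alpha V_\alpha \]
is regular along every prime divisor of $(\PP^1)^r$ and along all the divisors $E$ of Step 1.

\smallskip
\noindent STEP 3: \emph{We have $V'=AF$, where $A$ is a traceless matrix with entries in $H^0((\PP^1)^r,\cO(2Y))$.}

Remove from $(\PP^1)^r$ all triple intersections of the $H_\alpha$ with $\alpha$ a pole, and blow up what is left of the closures of the sets $Z$ of Step 1. On the resulting smooth variety $\hat X$, the $\hat f_i$ generate an invertible sheaf $\hat{\mathcal{L}}$ and define a morphism $\hat f$ to $\PP^r$. The removed set has codimension three, so
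\[ H^1(\hat X,\cO(Y))=H^1((\PP^1)^r,\cO(Y))=0. \]
Let $\Psi$ be the diagonal matrix with entries $\Psi_i=f_i/\hat f_i$. The ratios $\Psi_i/\Psi_j$ lie in $H^0(\cO(Y))$ and are units outside $Y$. Along a component of $Y$, the matrix $\Psi^{-1}$ has a simple pole. Hence $\Psi^{-1}V'$ is a global section of $\hat f^*T_{\PP^r}(Y)$. By the Euler sequence, it lifts to $H^0(\hat{\mathcal{L}}(Y))^{r+1}$. Multiplying by a polynomial equation of $Y$ and applying Lemma \ref{lem:res}, we see that
\[ H^0(\hat{\mathcal{L}}(Y))=\sum_j\hat f_j\,H^0(\cO(Y)). \]
Now multiply by $\Psi$ and subtract a scalar matrix. This proves Step 3.

\smallskip
\noindent STEP 4: \emph{A zero and a pole with the same edge.}

Let $\beta$ be a zero with edge $e$ and vector $w$. Let $p\in S(e,w)\cap S(e,\eps_a)$ be a point where neither $w\cdot\xi$ nor any $\xi_b$ vanishes. Let $\tilde\nu$ be the representative of $\nu(p)$ with $a$-th coordinate $\delta_{e,a}$. We claim that
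\begin{equation}\label{zero}
A+(w\cdot\tilde\nu)\,\frac{x^w}{h_\beta}\,J_e\quad\text{is regular along $H_\beta$ modulo scalar matrices.}
\end{equation}
If not, let $A'$ be the leading polar coefficient of its traceless part. It is a non-zero traceless matrix of functions on $H_\beta$. By Step 3, its entries are regular away from the other components of $Y$, and their degrees are bounded in terms of $r$ and $\cW$ alone.

Let $\alpha$ be any of the $s$ poles of type $(e,a)$, and let $Z\subset H_\alpha\cap H_\beta$ be as in \eqref{base}. Along $C_z$, the ratio $h_\beta/h_\alpha$ is a unit that does not depend on $z$. So the value $\bar F$ and the derivative $\bar F'$ of $F|_{C_z}$ at $z$ are vectors of rational functions on $Z$. Condition \eqref{base} gives
\begin{equation}\label{wedge}
\bar F\wedge\bar F'\wedge A'\bar F=0\qquad\text{on }Z.
\end{equation}

As $r\ge4$, we can choose $b,b'$ such that $\eps_a,w,\eps_b,\eps_{b'}$ are independent. Let $i,j,j',l$ be distinct vertices, and let $\alpha',\alpha''$ be poles of types $(\{i,j\},b)$ and $(\{i,j'\},b')$. No other hypersurface passes through a general point of a component of $Z\cap H_{\alpha'}\cap H_{\alpha''}$. At such a point, up to units, the ratios $f_j/f_i$ and $f_{j'}/f_i$ are $h_{\alpha''}$ and $h_{\alpha'}$, while $f_l/f_i$ is $h_{\alpha'}h_{\alpha''}$. Thus the value of $F/f_i$ is the $i$-th basis vector, and its derivative along the germ is non-zero and supported on $\{j,j'\}$. By \eqref{wedge}, the entry $A'_{li}$ vanishes there.

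Consider the restriction of an entry of $A'$, or of a difference of entries, to $H_\beta$, to $Z$, or to a component of $Z\cap H_{\alpha'}$. If it is non-zero, B\'ezout's theorem bounds the number of prime divisors on which it vanishes by a constant depending only on $r$ and $\cW$. This is the constant that $s$ was chosen to exceed. Letting first $\alpha''$, then $\alpha'$, then $\alpha$ run through their $s$ values, we find that $A'_{li}=0$ on $H_\beta$.

Hence $A'$ is diagonal. Now \eqref{wedge} says that the vectors $(1)_i$, $(\bar f'_i/\bar f_i)_i$ and $(A'_{ii})_i$ are dependent. Along $Z\cap H_{\alpha'}$ the second has a simple pole, with residue proportional to the diagonal of $J_{\{i,j\}}$. So the entries $A'_{ll}$ with $l\ne i,j$ agree there, and as before they agree on $H_\beta$. Since $\{i,j\}$ is arbitrary, $A'$ is scalar. This contradiction proves \eqref{zero}.

\smallskip
The matrix $J_e$ is not scalar. By \eqref{zero}, the number $w\cdot\tilde\nu$ therefore depends only on $\beta$, and not on $p$ or $a$. Take first $p=p_e$ and let $a$ vary. The $r$ representatives of $\nu(p_e)$ differ by multiples of $\xi(p_e)$, and $w\cdot\xi(p_e)\ne0$, so they coincide. In other words, $\delta_e=(\delta_{e,a})_a$ represents $\nu(p_e)$. Together with Step 2, this gives $\nu\in\cT$. Take next $e=e_0$, $a=1$ and $p\in S_0\cap S(e_0,w)$. Comparing with $p_{e_0}$ gives $w\cdot\nu_p=w\cdot\delta_{e_0}$. Hence $\nu\in\cT_0$.

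Finally, suppose that $\nu$ is constant. Absorbing $df(\nu)$ into $V$, we may assume that $\nu=0$. Then all the $\delta_{e,a}$ and all the $\tilde\nu$ vanish. So $V=AF$, and by \eqref{zero} the matrix $A$ has no poles on $(\PP^1)^r$. It is constant, and the section comes from $H^0(T_{\PP^r})$.
\end{proof}

We are now ready for the main result.

\begin{thm}\label{thm:main}
Let $r\ge4$ and $k\ge0$. For infinitely many $g$ there are a degree $d$ and a generically smooth component $\mathcal{Z}$ of $\mathcal{H}_{d,g,r}$ such that
\[ \dim\mathcal{Z}=r^2+2r+k\qquad\text{and}\qquad\dim\pi(\mathcal{Z})=k. \]
For $k=0$, the component $\mathcal{Z}$ is the closure of the orbit of a smooth, irreducible, non-degenerate curve $C$ with $H^0(N_{C/\PP^r})\cong H^0(T_{\PP^r})$.
\end{thm}

\begin{proof}
Let $n$ be a large prime and let $C=f(C_n)$. By \eqref{genus}, its genus tends to infinity with $n$. Let the data vary over the germ $\cP_0$ of Proposition \ref{prop:pin}(iv), with each $c_\alpha$ following as an $n$-th root of $\theta_e^w$. The curves $C_n$ form a smooth family, on whose total space the divisors of the $h_\alpha$ are supported on disjoint sections. Thus \eqref{f} defines a morphism on the total space, and it embeds the fibres near the central one.

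A curve of genus at least two is a Galois cover of $\PP^1$ in only finitely many ways, so this family has $k$ moduli. Hence $C$ lies on a component $\mathcal{Z}$ with $\dim\pi(\mathcal{Z})\ge k$. The orbit of a non-degenerate curve of genus at least two has dimension $r^2+2r$. Using Proposition \ref{prop:h0}, we get
\[ r^2+2r+k\le r^2+2r+\dim\pi(\mathcal{Z})\le\dim\mathcal{Z}\le h^0(N_{C/\PP^r})\le r^2+2r+k. \]
Equality holds throughout, so the Hilbert scheme is smooth at $C$. For $k=0$ the orbit of $C$ is open in it.
\end{proof}

Combining this with the result for space curves gives the complete answer.

\begin{cor}\label{cor:main}
For $r\ge3$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\mathcal{H}_{d,g,r}$ has a component rigid in moduli for some $d$ and some $g>0$;
\item[(ii)] $\PP^r$ contains a rigid curve that is not a rational normal curve;
\item[(iii)] $\PP^r$ contains rigid curves of arbitrarily large genus;
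\item[(iv)] $r\ge4$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, (iv) implies (iii), and (iii) implies both (i) and (ii). By \cite[Corollary 3.6]{KKL}, both (i) and (ii) are false for $r=3$.
\end{proof}

\begin{rmk}
The degree of our curves has order $n^{r-1}$ and their genus has order $n^r$. Thus $g$ has order $d^{r/(r-1)}$. For $r=4$ they lie between the linear range of \cite[Theorem 4.1]{KKL} and the range $g>3d^{3/2}+O(d)$ of \cite{C}. We do not determine the exact set of pairs $(d,g)$ for which rigid curves exist. In particular, we do not know whether $g/d$ can stay bounded along an infinite sequence of rigid curves in a fixed $\PP^r$.
\end{rmk}

\begin{thebibliography}{GHS}

\bibitem[C]{C} D. Chen, \emph{On the dimension of the Hilbert scheme of curves}, Math. Res. Lett. \textbf{16} (2009), 941--954.

\bibitem[E]{E} J.-H. Evertse, \emph{The number of solutions of linear equations in roots of unity}, Acta Arith. \textbf{89} (1999), 45--51.

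\bibitem[FP]{FP} B. Fantechi and R. Pardini, \emph{On the Hilbert scheme of curves in higher-dimensional projective space}, Manuscripta Math. \textbf{90} (1996), 1--15.

\bibitem[GHS]{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[HH]{HH} R. Hartshorne and A. Hirschowitz, \emph{Smoothing algebraic space curves}, in: Algebraic Geometry, Sitges 1983, Lecture Notes in Math. \textbf{1124}, Springer, 1985, 98--131.

\bibitem[HM]{HM} J. Harris and I. Morrison, \emph{Moduli of Curves}, Graduate Texts in Math. \textbf{187}, Springer, 1998.

\bibitem[K]{K} C. Keem, \emph{Hilbert scheme of smooth projective curves of unexpected dimension \& existence of a component with less than the expected number of moduli}, arXiv:2601.02235.

\bibitem[KKL]{KKL} C. Keem, Y.-H. Kim and A. F. Lopez, \emph{Irreducibility and components rigid in moduli of the Hilbert scheme of smooth curves}, Math. Z. \textbf{292} (2019), 1207--1222; arXiv:1605.00297.

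\bibitem[L]{L} M. Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. \textbf{78} (1984), 299--327.

\bibitem[S]{S} E. Sernesi, \emph{On the existence of certain families of curves}, Invent. Math. \textbf{75} (1984), 25--57.

\bibitem[V]{V} R. Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006), 569--590.

\end{thebibliography}

\end{document}
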